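\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eop}{\hfill$\Box$}

\begin{document}

\title{Prescribed singular times for the harmonic map flow into the round sphere and optimality of partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The singular set of a stationary harmonic map flow in $n$ space dimensions has vanishing $n$-dimensional parabolic measure. We prove that the exponent $n$ cannot be lowered, even for a Euclidean domain and the round two-sphere. For every compact null set $K$ of times there is a stationary flow, a strong limit of smooth flows, whose singular set is the product of a plane of codimension two with $K$. For weak limits of smooth flows, $K$ may have positive measure.

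As an application we obtain weak solutions of bounded energy in two space dimensions which are discontinuous on a set of positive space-time volume.
\end{abstract}

\section{Introduction}

We first describe the background and then state the results. Precise definitions follow in section 2.

Rivi\`ere \cite{Riv} proved that in dimension two every $W^{1,2}$ solution of
\begin{equation}\label{system}
-\Delta u=\Omega\cdot\nabla u
\end{equation}
with antisymmetric $\Omega\in L^2$ is continuous. In dimension $n\geq3$ the theory requires smallness in a scale invariant norm. Rivi\`ere and Struwe \cite{RivSt} obtained regularity in Morrey spaces, and Keller \cite{Ke} constructed the conservation laws in the Besov-Morrey space $B^0_{\mathcal{M}^n_2,2}$ (see also \cite{Ba}).

The model case is that of harmonic maps into a round sphere, where $\Omega^i_j=u^i\nabla u^j-u^j\nabla u^i$. A stationary harmonic map is smooth outside an $\mathcal{H}^{n-2}$-null set (\cite{Ev}, \cite{Be}), while the singular set of a minimiser has codimension at least three \cite{SU}. This raises a basic question about the whole theory: \textbf{is codimension two a limitation of the method, or does it really occur?}

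Jiang, Li and Yu \cite{JLY} recently showed that it occurs for certain smooth metrics on $S^2\times\mathbb{T}^3$. They first construct an approximate solution and then design the target metric so that it absorbs the error. As they point out, this gives no information about round, or real analytic, targets.

In this paper we answer the question for the round sphere and the parabolic form of (\ref{system}), the harmonic map flow
\begin{equation}\label{flow}
\partial_tu-\Delta u=\Omega\cdot\nabla u=|\nabla u|^2u .
\end{equation}
Let $\mathcal{P}^n$ be the $n$-dimensional parabolic Hausdorff measure. Space-time has parabolic dimension $n+2$, so $n$ again corresponds to codimension two. The following is classical.

\begin{theorem}\label{known}
\begin{itemize}
\item[i)] (\cite{Fe}; see also \cite{CLL}, and \cite{Liu} for general targets) There is $\varepsilon_0>0$ such that a stationary solution of (\ref{flow}) is smooth near the centre of every parabolic ball $P_\rho$ with $\rho^{-n}\int_{P_\rho}|\nabla u|^2\leq\varepsilon_0$. In particular $\mathcal{P}^n(\sing u)=0$.
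\item[ii)] (\cite{St88}, \cite{LW}) If $u$ is a weak limit of smooth solutions with uniformly bounded energy, then $\sing u$ has locally finite $\mathcal{P}^n$-measure.
\end{itemize}
\end{theorem}

Better bounds are known when harmonic spheres in the target are excluded (\cite{LW}, \cite{CHN}, \cite{FWWZ}). In the other direction, a bubble which has collapsed can be inflated again. This reverse bubbling was discovered in \cite{To} and \cite{BDH}, and continuations of this kind with finitely many singular points are constructed in \cite{DPW}.

Our main result shows that both parts of theorem \ref{known} are optimal. Let $B$ be the Euclidean unit ball of $\R^n=\R^2\times\R^{n-2}$ and put $\Sigma=B\cap(\{0\}\times\R^{n-2})$. The sphere $S^2$ always carries the round metric.

\begin{theorem}\label{main}
Let $n\geq2$ and let $K\subset\R$ be a non-empty compact set without interior points. There are a weak solution $u:B\times\R\to S^2$ of (\ref{flow}) and smooth solutions $u_k$ on $\overline B\times\R$ with
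\[
\sup_{k,t}\int_B|\nabla u_k|^2+|\partial_tu_k|^2\,dx<\infty
\]
such that the following holds.
\begin{itemize}
\item[i)] $\sing u=\Sigma\times K$, and $u$ is discontinuous at every point of this set.
\item[ii)] $u_k\to u$ locally smoothly outside $\Sigma\times K$, and weakly in $W^{1,2}(B\times J)$ for every bounded interval $J$.
\item[iii)] If $K$ has Lebesgue measure zero, the convergence in $W^{1,2}(B\times J)$ is strong. Then $u$ is stationary and satisfies the local energy inequality with equality.
\end{itemize}
\end{theorem}

\begin{Corollary}\label{sharp}
Let $n\geq2$ and let $N$ be a closed manifold which contains a totally geodesic round two-sphere, for instance $S^m$, $\mathbb{CP}^{m-1}$ or $SU(m)$, $m\geq2$, with the standard metric.
\begin{itemize}
\item[i)] Every number in $[n-2,n]$, including $n$, is the parabolic Hausdorff dimension of the singular set of a stationary flow $B\times\R\to N$.
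\item[ii)] There is a weak limit $u$ of smooth flows $B\times\R\to N$ of bounded energy with $\mathcal{P}^n(\sing u)>0$.
\end{itemize}
\end{Corollary}

For $n=2$ the elliptic theory needs no stationarity (\cite{He}, \cite{Riv}). One might therefore expect every weak solution of the planar flow to be smooth at least almost everywhere. This is false. We write $D_R$ for the disc of radius $R$ and $D=D_1$.

\begin{theorem}\label{weak}
\begin{itemize}
\item[i)] For every Cantor set $K\subset\R$ there is a weak solution $v:D\times\R\to S^2$ of (\ref{flow}) which is discontinuous at every point of $D\times K$ and smooth elsewhere. In particular, the singular set can fill all but an arbitrarily small part of the volume of $D\times(0,1)$.
\item[ii)] Every weak solution on $D\times J$ is smooth on $D\times J'$ for some open dense subset $J'$ of the interval $J$.
\end{itemize}
\end{theorem}

Part ii) is a short consequence of known estimates. We include it to show that the set of singular times in i) cannot contain an interval.

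All our examples come from the next theorem, which says that the scale of a bubble can be prescribed as a function of time. Let $p=(0,0,1)$.

\begin{theorem}\label{scale}
There are absolute constants $A$ and $C$ with the following property. Let $\psi:\R\to[A,\infty)$. Assume that for every $t_0\in\R$ the function $\psi$ extends holomorphically to the disc $|t-t_0|<A/\psi(t_0)$, and that on this disc
\begin{equation}\label{hyp}
|\psi(t)-\psi(t_0)|\leq\psi(t_0)/100 .
\end{equation}
Then there is a smooth solution $u:D_2\times\R\to S^2$ of (\ref{flow}) with $u(0,t)=-p$ such that, with $\lambda=e^{-\psi(t)}$ and $r=|z|$,
\begin{equation}\label{pointwise}
|u(z,t)-p|\leq\frac{C\lambda}{\lambda+r}+C\lambda^{2/5},\qquad
|\nabla u(z,t)|\leq\frac{C\lambda}{\lambda^2+r^2}+C\lambda^{2/5},
\end{equation}
\begin{equation}\label{integral}
\|\partial_tu(\cdot,t)\|_{L^2(D_2)}+\Big|\frac12\int_{D_2}|\nabla u(\cdot,t)|^2-4\pi\Big|\leq C\lambda^{1/5}.
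\end{equation}
\end{theorem}

The proof has three ingredients.
\begin{itemize}
\item \textbf{Solving in the radial direction.}
We prescribe the equivariant solution at $r=0$ and integrate outwards, using analyticity in the remaining variable. This starting point is taken from \cite{JLY}, where the elliptic equation is solved in a thin tube and the solution is then cut off.
\item \textbf{No cut-off is needed for the heat operator.}
Data which are holomorphic on a time disc of radius $h$ can be continued to $r=2$ at the cost of a factor $e^{C/h}$. This is the mechanism behind Tychonoff's example \cite{Ty} and the flatness method in control theory \cite{LMR}. The loss is harmless if $1/h$ is small compared with $\psi=\log(1/\lambda)$.
\item \textbf{A complex logarithmic radius.}
If $\lambda$ had to be nearly constant on the time disc, as in \cite{JLY}, the last condition would force $|\psi'|\lesssim\psi$. Then $\lambda$ could never approach zero in bounded time. On the larger discs allowed by (\ref{hyp}), $\lambda$ winds around the origin and the bubble $2\arctan(\lambda/r)$ has singularities at real values of $r$. We avoid them by treating $\log(r/\lambda)$ as an independent complex variable, and return to real $r$ only far away from the bubble.
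\end{itemize}

\begin{Remark}
\normalfont
\begin{itemize}
\item For $n=2$, theorems \ref{known} and \ref{main} show that a compact set is the set of singular times of a stationary flow if and only if it has measure zero. In the examples of theorem \ref{main} the initial and boundary values are smooth, and the energy can be kept below any number larger than $4\pi$.
\item Stationarity is understood in the sense of distributions, as in \cite{Fe}. At times in $K$ our flows are constant, and for a null set $K$ the energy identity holds between any two times outside $K$. The boundary values depend on time. Our results thus concern interior regularity, and they do not conflict with Struwe's theorem \cite{St85} on closed surfaces.
\item The flows of theorem \ref{main} do not depend on the last $n-2$ variables. For a function $f$ of two variables one has $\|f\|_{\mathcal{M}^n_2(\R^n)}\leq C\|f\|_{L^2(\R^2)}$. Applying this to each dyadic block shows that $\Omega$ and $\nabla u$, extended by zero outside $D\times\R^{n-2}$, are bounded in the space $B^0_{\mathcal{M}^n_2,2}$ of \cite{Ke}, uniformly in time. Such a bound therefore does not reduce the dimension of the singular set.
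\item We do not settle the elliptic question for a Euclidean domain and a round sphere. The second ingredient above has no analogue for the Laplacian.
\end{itemize}
\end{Remark}

Section 2 fixes the terminology and lists the auxiliary results. All proofs are in section 3.

\section{Definitions and preliminary results}

\subsection{Weak and stationary solutions}

\begin{Definition}[Weak solutions]
A weak solution on $B\times J$ is a map $u$ into $S^2$ with $\nabla u\in L^\infty(J,L^2(B))$ and $\partial_tu\in L^2_{loc}(J,L^2(B))$ which satisfies (\ref{flow}) in the sense of distributions. Its singular set $\sing u$ is the complement of the largest open set on which $u$ is smooth.
\end{Definition}

We call $u$ discontinuous at a point if its essential oscillation on the neighbourhoods of that point is bounded below by a positive number.

\begin{Definition}[Stationary solutions]
A weak solution is stationary if
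\begin{equation}\label{inner}
\iint\frac12|\nabla u|^2\operatorname{div}X-\sum_{i,j}\partial_iu\cdot\partial_ju\,\partial_iX^j-\partial_tu\cdot(X\cdot\nabla)u=0,
\end{equation}
\begin{equation}\label{energy}
\iint\frac12|\nabla u|^2\partial_t\eta-|\partial_tu|^2\eta-\partial_tu\cdot(\nabla\eta\cdot\nabla)u\geq0
\end{equation}
for all $X\in C_0^\infty(B\times J,\R^n)$ and all $\eta\in C_0^\infty(B\times J)$ with $\eta\geq0$.
\end{Definition}

The definitions for other targets are analogous. If $\nabla^2u\in L^2_{loc}$, in particular if $u$ is smooth, we may multiply (\ref{flow}) by $(X\cdot\nabla)u$ and by $\eta\,\partial_tu$. Then (\ref{inner}) holds and (\ref{energy}) is an equality.

Parabolic balls, measures and dimensions refer to the distance $\max(|x-x'|,|t-t'|^{1/2})$.

\subsection{Two known results}

\begin{Lemma}[Unique continuation, \cite{Mi}]\label{ucp}
Let $\omega$ be a smooth solution of $\omega_t=\omega_{rr}+a\omega_r+c\omega$ on a rectangle $(r_1,r_2)\times J$, where $a$ and $c$ are smooth. If $\omega$ vanishes on $(r_1,r')\times J$ for some $r'>r_1$, then $\omega\equiv0$.
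\end{Lemma}

\begin{Lemma}[\cite{Ru}]\label{slice}
There are $\varepsilon_1>0$ and $C$ such that the following holds. If $f\in W^{1,2}(D,S^2)$ solves $\Delta f+|\nabla f|^2f=k\in L^2(D)$ weakly and $\int_D|\nabla f|^2\leq\varepsilon_1$, then $\|\nabla^2f\|_{L^2(D_{1/2})}\leq C(1+\|k\|_{L^2(D)})$.
\end{Lemma}

\subsection{Two elementary lemmas}

The first lemma provides scales which degenerate exactly on $K$.

\begin{Lemma}\label{psi}
Let $K\subset\R$ be compact and non-empty, and let $M\geq10^5A$. There are functions $\psi_\delta\geq M$, $\delta>0$, which satisfy the hypotheses of theorem \ref{scale} and have the following two properties. They are bounded on compact subsets of $\R\setminus K$, uniformly in $\delta$, and $\psi_\delta\to\infty$ uniformly on $K$ as $\delta\to0$.
\end{Lemma}

The second lemma is used to recover a time derivative by two radial integrations.

\begin{Lemma}\label{abel}
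For $\kappa>0$ and $x<x_*$ we have
\[
\int_{-\infty}^x\frac{e^{\kappa(x'-x)}}{x_*-x'}\,dx'\leq\frac1{\sqrt{\kappa(x_*-x)}},\qquad
\int_{-\infty}^x\frac{e^{\kappa(x'-x)}}{\sqrt{\kappa(x_*-x')}}\,dx'\leq\frac2\kappa .
\]
\end{Lemma}

Both lemmas are proved at the end of section 3.

\section{Proofs}

\subsection{The equivariant equation}

Write $z=re^{i\varphi}$ and $u=(e^{i\varphi}\sin\theta,\cos\theta)$ with $\theta=\theta(r,t)$. For $r>0$, equation (\ref{flow}) is equivalent to
\begin{equation}\label{theta}
\theta_t=\theta_{rr}+\frac{\theta_r}r-\frac{\sin2\theta}{2r^2}.
\end{equation}
We need two reformulations.

Near the origin we put $\theta=2\arctan e^{-\sigma}$. Then $\sin\theta=\sech\sigma$, $\cos\theta=\tanh\sigma$ and $d\theta=-\sech\sigma\,d\sigma$, so (\ref{theta}) becomes
\[
r^2\sigma_t=(r\partial_r)^2\sigma+\big(1-(r\sigma_r)^2\big)\tanh\sigma .
\]
We look for $\sigma$ in the form
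\begin{equation}\label{ansatz}
\sigma=\xi-\phi(\xi,t),\qquad\xi=\log r+\psi(t),
\end{equation}
and set $g=\phi_\xi$. The choice $\phi=0$ is the bubble of scale $e^{-\psi}$. We have $r\sigma_r=1-g$ and $\sigma_t=\psi'(1-g)-\phi_t$. Hence the equation reads
\begin{equation}\label{geq}
g_\xi-2g\tanh\xi=F[g],
\end{equation}
where
\begin{equation}\label{F}
\begin{split}
F[g]={}&e^{2\xi-2\psi}\big(\phi_t-\psi'(1-g)\big)\\
&+2g\big(\tanh(\xi-\phi)-\tanh\xi\big)-g^2\tanh(\xi-\phi).
\end{split}
\end{equation}

Away from the origin we use $b=\theta_r+\theta/r$ and write (\ref{theta}) as
\begin{equation}\label{beq}
(r\theta)_r=rb,\qquad b_r=\theta_t+\frac{\sin2\theta-2\theta}{2r^2}.
\end{equation}

Both problems will be solved by contraction on time discs which shrink as the radius grows, as in Walter's proof of the Cauchy-Kovalevskaya theorem \cite{Wa}.

\subsection{Proof of theorem \ref{scale}}

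We construct the solution near a given time $t_0$, which we take to be $0$, and afterwards check that the local solutions agree. In this subsection
\[
\psi_0=\psi(0),\qquad\lambda=e^{-\psi_0},\qquad h=A/\psi_0,\qquad r_0=\lambda^{1/4}.
\]
The letter $C$ denotes absolute constants which do not depend on $A$. Since $\psi_0\geq A$, any expression $C\psi_0^k\lambda^\alpha$ with fixed $k$ and $\alpha>0$ is as small as we wish once $A$ is large. We use this finitely many times.

We have $1/h\leq\psi_0$. By (\ref{hyp}) and Cauchy's estimate,
\begin{equation}\label{basic}
|e^{-2\psi(t)}|\leq\lambda^{1.98},\qquad|\psi'(t)|\leq\psi_0^2\qquad\text{for }|t|<h/2 .
\end{equation}

\medskip\noindent\textbf{\textit{Step 1: the complex domain}}\medskip

For $\xi\in\mathbb{C}$ write $s=\operatorname{Re}\xi$ and $s_+=\max(s,0)$, and let
\[
G=\{s<-1\}\cup\{|\operatorname{Im}\xi|<(1+s_+)/2\}.
\]
The zeros of $\cosh$ have distance at least $0.9$ from $G$. Therefore $C^{-1}e^{|s|}\leq|\cosh\xi|\leq e^{|s|}$ on $G$, and $\tanh$ and $\tanh'$ are bounded on the $\frac12$-neighbourhood of $G$.

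Put $s_1=0.8\,\psi_0$ and
\[
\mathcal{G}=\Big\{(\xi,t)\in G\times\mathbb{C}:\ |t|<\frac h2\big(1-e^{s-s_1}\big)\Big\}.
\]
For fixed $t$ with $|t|<h/2$, the fibre of $\mathcal{G}$ is the simply connected set $G\cap\{s<s_*\}$, where $s_*\leq s_1$ is defined by $|t|=\frac h2(1-e^{s_*-s_1})$.

The symbol $\int_{-\infty}^\xi$ means integration along the path
\[
\gamma(s')=s'+i\operatorname{Im}\xi\,\frac{1+s'_+}{1+s_+},\qquad-\infty<s'\leq s .
\]
This path stays in the fibre, and $|\gamma'|\leq2$. The integrands below are holomorphic and decay exponentially as $s\to-\infty$. By Cauchy's theorem their integrals are holomorphic primitives.

\medskip\noindent\textbf{\textit{Step 2: the inner solution}}\medskip

Let $w(s)=e^{2s+s_+/4}$. Both $e^{-2s}w(s)$ and $e^{-2|s|-s/4}w(s)$ are non-decreasing. So for $s'\leq s$,
\begin{equation}\label{weight}
w(s')\leq e^{2(s'-s)}w(s),\qquad
\Big|\frac{\cosh^2\xi}{\cosh^2\gamma(s')}\Big|\,w(s')\leq Ce^{(s'-s)/4}w(s).
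\end{equation}
Let $\mathcal{X}$ be the complete metric space of holomorphic functions $g$ on $\mathcal{G}$ which are real for real arguments, are $i\pi$-periodic in $\xi$ for $s<-1$, and satisfy
\[
\|g\|:=\sup_{\mathcal{G}}|g|/w(s)\leq\lambda^{1.9}.
\]
For $g\in\mathcal{X}$ put $\phi=\int_{-\infty}^\xi g$. By (\ref{weight}), $|\phi|\leq\|g\|w(s)$. Since $w(s_1)=\lambda^{-1.8}$, we get
\begin{equation}\label{small}
|g|,\ |\phi|\leq\lambda^{0.1}\leq1/2\qquad\text{on }\mathcal{G}.
\end{equation}
In particular $F[g]$ is holomorphic on $\mathcal{G}$. We define
\[
(Tg)(\xi,t)=\cosh^2\xi\int_{-\infty}^\xi\frac{F[g](\xi',t)}{\cosh^2\xi'}\,d\xi' .
\]
This operator preserves reality and periodicity, and a fixed point solves (\ref{geq}).

We first estimate $\phi_t$. The function $g(\gamma(s'),\cdot)$ is holomorphic on the disc around $t$ of radius
\[
\frac h2e^{-s_1}(e^{s_*}-e^{s'})\geq\frac h2e^{s'-s_1}(s_*-s').
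\]
Cauchy's estimate, (\ref{weight}) and lemma \ref{abel} give
\[
|\phi_t(\xi,t)|\leq\frac4h\|g\|\,w(s)e^{s_1-s}\int_{-\infty}^s\frac{e^{s'-s}}{s_*-s'}\,ds'
\leq4\psi_0\|g\|\,\frac{w(s)e^{s_1-s}}{\sqrt{s_*-s}} .
\]
On $\mathcal{G}$ we have $e^{2s}\leq e^{s+s_1}\leq\lambda^{-1.6}$. Together with (\ref{basic}) this yields
\[
|e^{2\xi-2\psi}(\phi_t+\psi'g)|\leq4\psi_0^2\lambda^{0.38}\|g\|\,w(s)\Big(1+\frac1{\sqrt{s_*-s}}\Big).
\]
This estimate is linear in $g$, so it also applies to differences. By (\ref{small}), the second line of (\ref{F}) is Lipschitz in the values $(g,\phi)$ with constant $C\lambda^{0.1}$. Hence for $g_1,g_2\in\mathcal{X}$
\[
|F[g_1]-F[g_2]|\leq C\lambda^{0.1}\|g_1-g_2\|\,w(s)\Big(1+\frac1{\sqrt{s_*-s}}\Big).
\]
Moreover $|F[0]|\leq\psi_0^2\lambda^{1.98}w(s)$. The second inequality in (\ref{weight}) and the second inequality of lemma \ref{abel}, with $\kappa=1/4$, now give
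\[
\|Tg_1-Tg_2\|\leq C\lambda^{0.1}\|g_1-g_2\|\leq\tfrac12\|g_1-g_2\|,\qquad
\|T0\|\leq C\psi_0^2\lambda^{1.98}\leq\tfrac12\lambda^{1.9}.
\]
So $T$ is a contraction of $\mathcal{X}$. From now on $g=\lim T^k0$ is its fixed point.

We shall use the following observation, which holds because $\lambda^{0.04}\leq1/2$:
\begin{equation}\label{room}
(\xi,t)\in\mathcal{G}\qquad\text{whenever }\xi\in G,\quad s\leq0.76\,\psi_0,\quad|t|<h/4 .
\end{equation}
For $0<r\leq r_0$ and real $|t|<h/4$, the number $\xi=\log r+\psi(t)$ is real and at most $0.76\,\psi_0$. Thus (\ref{ansatz}) defines a real solution of (\ref{theta}) in this range.

The corresponding map is smooth at $z=0$. Indeed, $\phi$ is bounded and $i\pi$-periodic for $s<-1$. So there $\phi=\Phi(e^{2\xi},t)$, where $\Phi$ extends holomorphically to $e^{2\xi}=0$. Near the origin we then have
\[
u=\frac{(2W,|W|^2-1)}{1+|W|^2},\qquad
W=e^{\sigma+i\varphi}=z\exp\big(\psi(t)-\Phi(|z|^2e^{2\psi(t)},t)\big).
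\]
In particular $u(0,t)=-p$.

\medskip\noindent\textbf{\textit{Step 3: Cauchy data at $r=r_0$}}\medskip

Now let $t$ be complex with $|t|<h/4$. By (\ref{hyp}), $\xi=\log r_0+\psi(t)$ satisfies
\[
|\xi-0.75\,\psi_0|\leq0.01\,\psi_0 .
\]
Hence $\xi\in G$, (\ref{room}) applies, and $|e^{-\sigma}|\leq C\lambda^{0.74}$. Consequently
\[
\theta=2\arctan e^{-\sigma}\qquad\text{and}\qquad r_0\theta_r=-(1-g)\sech\sigma
\]
extend holomorphically to $|t|<h/4$ and are bounded by $C\lambda^{0.74}$. With $\varepsilon=\lambda^{0.48}$, the functions $\theta_0=\theta(r_0,\cdot)$ and $b_0=b(r_0,\cdot)$ therefore satisfy
\begin{equation}\label{data}
|\theta_0|\leq\varepsilon r_0,\qquad|b_0|\leq\varepsilon\qquad\text{for }|t|<h/4 .
\end{equation}

\medskip\noindent\textbf{\textit{Step 4: the outer solution}}\medskip

Put $\kappa=256/h$. If $A\geq51200$, then
\begin{equation}\label{loss}
e^{2\kappa}=\lambda^{-512/A}\leq\lambda^{-0.01}.
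\end{equation}
This is where the size of the discs in theorem \ref{scale} is needed. Let
\[
\mathcal{O}=\Big\{(r,t)\in[r_0,2]\times\mathbb{C}:\ |t|<\frac h{32}(4-r)\Big\}.
\]
Let $\mathcal{Y}$ be the complete metric space of continuous functions $b$ on $\mathcal{O}$ which are holomorphic in $t$, are real for real $t$, and satisfy
\[
\|b\|_\kappa:=\sup_{\mathcal{O}}e^{-\kappa r}|b|\leq2\varepsilon .
\]
Following (\ref{beq}), we define
\[
\theta[b]=\frac1r\Big(r_0\theta_0+\int_{r_0}^r\rho\,b\,d\rho\Big),\qquad
Ub=b_0+\int_{r_0}^r\Big(\partial_t\theta[b]+\frac{\sin2\theta[b]-2\theta[b]}{2\rho^2}\Big)d\rho .
\]
By (\ref{data}) and (\ref{loss}),
\begin{equation}\label{outersmall}
|\theta[b]|\leq2\varepsilon re^{\kappa r}\leq2\lambda^{0.47}r,\qquad|b|\leq2\lambda^{0.47}.
\end{equation}

Let $b_1,b_2\in\mathcal{Y}$, $\beta=b_1-b_2$ and $\vartheta=\theta[b_1]-\theta[b_2]$. For given $t$ put $r_*=4-32|t|/h$. Then $\beta(\rho,\cdot)$ is holomorphic on the disc of radius $h(r_*-\rho)/32$ around $t$. The two inequalities of lemma \ref{abel} give in turn
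\[
|\vartheta_t(r,t)|\leq\frac{32}h\|\beta\|_\kappa\int_{r_0}^r\frac{e^{\kappa\rho}}{r_*-\rho}\,d\rho
\leq\frac{32}h\,\frac{\|\beta\|_\kappa e^{\kappa r}}{\sqrt{\kappa(r_*-r)}}
\]
and
\[
\int_{r_0}^r|\vartheta_t|\,d\rho\leq\frac{64}{h\kappa}\|\beta\|_\kappa e^{\kappa r}=\frac14\|\beta\|_\kappa e^{\kappa r}.
\]
The derivative of $\sin2\theta-2\theta$ is $O(\theta^2)$. By (\ref{outersmall}), the nonlinear integrands in $Ub_1$ and $Ub_2$ thus differ by at most $C\lambda^{0.94}|\vartheta|\leq C\lambda^{0.94}\|\beta\|_\kappa e^{\kappa\rho}$. It follows that
\[
\|Ub_1-Ub_2\|_\kappa\leq\tfrac13\|\beta\|_\kappa .
\]
On $\mathcal{O}$ we have $|t|<h/8$, so $|\theta_0'|\leq8\varepsilon r_0/h$. This gives
\[
\|U0\|_\kappa\leq\varepsilon+16\psi_0r_0\,\varepsilon+C\varepsilon^3\leq\tfrac43\varepsilon .
\]
Hence $U$ is a contraction of $\mathcal{Y}$.

Its fixed point solves (\ref{beq}) for $r_0\leq r\leq2$ and $|t|<h/16$. All $t$-derivatives are continuous by Cauchy's formula, and (\ref{beq}) then shows inductively that $\theta$ is smooth. At $r=r_0$ the inner and the outer solution have the same Cauchy data, and by (\ref{theta}) these determine all higher derivatives. Together the two pieces form a smooth solution of (\ref{flow}) on $D_2\times(-h/16,h/16)$.

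\medskip\noindent\textbf{\textit{Step 5: the local solutions agree}}\medskip

Consider two base times whose intervals overlap in an interval $J$. For real $(\xi,t)$, the iterates $T^k0$ are computed from $\psi$ by real integrations and differentiations which do not involve the base time. So the two functions $\theta$ coincide for small $r$ and $t\in J$.

Their difference solves $\omega_t=\omega_{rr}+\omega_r/r+c\,\omega$ on $(0,2)\times J$, with $c$ smooth. By lemma \ref{ucp} it vanishes. We obtain one smooth solution on $D_2\times\R$.

\medskip\noindent\textbf{\textit{Step 6: the estimates}}\medskip

Every time can serve as base time, so it is enough to consider $t=0$. We have $|\nabla u|^2=\theta_r^2+r^{-2}\sin^2\theta$ and $|\partial_tu|=|\theta_t|$. For $r\geq r_0$, (\ref{outersmall}) and Cauchy's estimate give
\[
|u-p|+|\nabla u|+|\partial_tu|\leq C\psi_0\lambda^{0.47}\leq C\lambda^{2/5}.
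\]
For $r\leq r_0$ we have $e^\sigma=e^{-\phi}r/\lambda$ and
\[
|u-p|=\frac2{\sqrt{1+e^{2\sigma}}},\qquad|\nabla u|^2=\frac{\sech^2\sigma}{r^2}\big(2(1-g)+g^2\big).
\]
With (\ref{small}) this proves (\ref{pointwise}). Since $d\sigma=(1-g)\,d\xi$, it also gives
\[
\frac12\int_{D_{r_0}}|\nabla u|^2=2\pi\big(1+\tanh\sigma(r_0,0)\big)+O(\lambda^{1/5})=4\pi+O(\lambda^{1/5}).
\]
Finally, (\ref{small}), (\ref{room}) and Cauchy's estimate show $|\phi_t|\leq C$ for $r\leq r_0$. Hence $|\partial_tu|\leq|\sigma_t|\leq C\psi_0^2$ there, and
\[
\|\partial_tu\|_{L^2(D_{r_0})}\leq C\psi_0^2\lambda^{1/4}\leq C\lambda^{1/5}.
\]
This proves (\ref{integral}). \eop

\subsection{Proof of theorem \ref{main}}

It suffices to treat $n=2$. In higher dimensions we take the same maps, independent of the last $n-2$ variables, and restrict them to $B$.

Let $\psi_\delta$ be given by lemma \ref{psi}, and let $u^\delta$ be the corresponding solutions from theorem \ref{scale}. By (\ref{integral}), $\nabla u^\delta$ and $\partial_tu^\delta$ are bounded in $L^\infty(\R,L^2(D_2))$, and the energy is at most $4\pi+Ce^{-M/5}$. By (\ref{pointwise}),
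\[
|\nabla u^\delta(z,t)|\leq C\min\big(|z|^{-1},e^{\psi_\delta(t)}\big)+C .
\]
The gradients are thus bounded, uniformly in $\delta$, on compact subsets of
\[
\mathcal{R}=(D_2\times\R)\setminus(\{0\}\times K).
\]
The interior $L^p$ and Schauder estimates for the heat operator then bound all derivatives on such sets. So there is a sequence $\delta_k\to0$ for which $u_k=u^{\delta_k}$ converges to a map $u$, locally smoothly on $\mathcal{R}$ and weakly in $W^{1,2}(D_2\times J)$ for bounded $J$. This is ii).

For $t\in K$ we have $e^{-\psi_{\delta_k}(t)}\to0$. Hence (\ref{pointwise}), (\ref{integral}) and Fatou's lemma give
\begin{equation}\label{onK}
u(z,t)=p,\qquad\partial_tu(z,t)=0\qquad\text{for }t\in K,\ z\neq0 .
\end{equation}
It follows that
\[
\int_D\partial_tu\cdot\zeta+\nabla u\cdot\nabla\zeta-|\nabla u|^2u\cdot\zeta\,dz=0
\]
for all $\zeta\in C_0^\infty(D,\R^3)$ and all $t$. Indeed, $u$ is a classical solution for $t\notin K$, and for $t\in K$ each term vanishes. Integrating in time, we see that $u$ is a weak solution.

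Next we prove i). Let $t_*\in K$, let $V$ be a neighbourhood of $(0,t_*)$, and fix $(z,t_*)\in V$ with $z\neq0$. As $K$ has no interior points, $V$ contains a point $(0,t)$ with $t\notin K$. The map $u$ is continuous near these two points, and its values there are $p$ and $-p$. So the essential oscillation of $u$ on $V$ equals $2$.

For iii), let $K$ be a null set. For every $t\notin K$ the maps $u_k(\cdot,t)$ and their first derivatives in space and time converge uniformly on $\overline D$. Their $L^2(D)$ norms are bounded uniformly in $k$ and $t$. Dominated convergence in $t$ gives strong convergence in $W^{1,2}(D\times J)$.

The smooth solutions $u_k$ satisfy (\ref{inner}), and (\ref{energy}) with equality. Both relations are quadratic in the first derivatives, so they pass to the limit. \eop

\subsection{Proof of corollary \ref{sharp}}

The parabolic dimension of $\Sigma\times K$ is $n-2+2\dim_HK$. For the upper bound, note that the product of $\Sigma$ with an interval of length $\rho^2\leq1$ is covered by $C\rho^{2-n}$ parabolic balls of radius $\rho$. For the lower bound, take the product of $\mathcal{H}^{n-2}$ on $\Sigma$ with a Frostman measure on $K$.

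There are compact null sets of every dimension in $[0,1]$, and they have no interior points. So i) for $N=S^2$ follows from theorem \ref{main}.

For ii), let $K$ be a Cantor set of positive length. The product of $\mathcal{H}^{n-2}$ on $\Sigma$ with Lebesgue measure on $K$ is non-zero and gives mass at most $C\rho^n$ to parabolic balls of radius $\rho$. Hence $\mathcal{P}^n(\Sigma\times K)>0$.

For general $N$ we compose $u$ and $u_k$ with a totally geodesic homothetic embedding $S^2\to N$. Smooth solutions are mapped to smooth solutions, and the proof of theorem \ref{main} applies to the composed maps. \eop

\subsection{Proof of theorem \ref{weak} i)}

Let $u:D_2\times\R\to S^2$ be the solution constructed above for the set $K$. By (\ref{integral}) the maps $t\mapsto u_k(\cdot,t)\in L^2(D_2)$ are uniformly Lipschitz. Hence $t\mapsto u(\cdot,t)$ is Lipschitz as well.

Enumerate the sets $V_l\times J_l$, where $V_l\subset D$ is a disc with rational centre and radius and $J_l$ is an open interval with rational end points which meets $K$. Since $K$ is perfect and nowhere dense, each $J_l$ contains infinitely many components of $\R\setminus K$. We can therefore choose pairwise different components $I_l\subset J_l$.

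Let $z_I$ be the centre of $V_l$ if $I=I_l$, and let $z_I=0$ for all other components $I$. Define
\[
v(z,t)=\begin{cases}u(z-z_I,t)&\text{if $t$ lies in the component $I$},\\ p&\text{if }t\in K,\end{cases}\qquad z\in D .
\]
By (\ref{onK}), the pieces fit together to a Lipschitz map $\R\to L^2(D)$. Its derivative vanishes at almost every $t\in K$, because $v$ is constant on $K$. The energy of $v$ is bounded, and $v$ is a smooth solution for $t\notin K$. As in the proof of theorem \ref{main}, the equation holds on almost every time slice. So $v$ is a weak solution.

Every neighbourhood of a point of $D\times K$ contains some $V_l\times I_l$. On this set $v$ is continuous and takes the value $-p$. Near the end points of $I_l$ it takes values arbitrarily close to $p$. Thus $v$ is discontinuous at every point of $D\times K$. \eop

\subsection{Proof of theorem \ref{weak} ii)}

A weak solution $v$ is continuous in time with values in $L^2(D)$ and bounded in $W^{1,2}(D)$. So it is weakly continuous in $W^{1,2}(D)$, and $t\mapsto\int_D|\nabla v(\cdot,t)|^2$ is lower semicontinuous. By Baire's theorem this function is continuous at a dense set of times $t_1$.

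At such a time, $v(\cdot,t)\to v(\cdot,t_1)$ strongly in $W^{1,2}(D)$ as $t\to t_1$. Hence there are $\rho>0$ and an open interval $J_1\ni t_1$ such that
\[
\int_{D'}|\nabla v(\cdot,t)|^2\leq\min(\varepsilon_0/2,\varepsilon_1)
\]
for all $t\in J_1$ and all discs $D'\subset D$ of radius at most $\rho$.

We apply lemma \ref{slice}, after rescaling, on almost every time slice with $k=\partial_tv$. This gives $\nabla^2v\in L^2_{loc}(D\times J_1)$. Thus $v$ is stationary on $D\times J_1$, and it is smooth there by theorem \ref{known} i). \eop

\subsection{Proof of lemma \ref{psi}}

For $j\geq0$ let $N_j$ be a maximal $2^{-j}$-separated subset of $K$. It has $O(2^j)$ elements, so $\sum_j4^{-j}\#N_j<\infty$. Put
\[
\psi_\delta(t)=M+M\sum_{j\geq0}\sum_{a\in N_j}\frac{4^{-j}}{((t-a)^2+\delta^2)^2}.
\]
These functions are bounded on compact subsets of $\R\setminus K$, uniformly in $\delta$.

Fix $t_0\in\R$ and let $d=(\dist(t_0,K)^2+\delta^2)^{1/2}$. We claim that
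\begin{equation}\label{lower}
\psi_\delta(t_0)\geq\frac M{100\,d}.
\end{equation}
This is clear if $d\geq1$. Otherwise choose $j$ with $d/2<2^{-j}\leq d$. There is $a\in N_j$ with $|t_0-a|\leq2d$. The corresponding term of the sum is at least $(d^2/4)(5d^2)^{-2}\geq1/(100\,d)$, which proves (\ref{lower}). In particular $\psi_\delta\geq M/(100\,\delta)$ on $K$.

Now let $t$ be complex with $|t-t_0|\leq10^{-3}d$. For $a\in K$ we have $|t_0-a\pm i\delta|\geq d$, so
\[
\Big|\frac{t-a\pm i\delta}{t_0-a\pm i\delta}-1\Big|\leq10^{-3}.
\]
Each term of the series is therefore holomorphic in $t$. Its relative deviation from its positive value at $t_0$ is at most $(1-10^{-3})^{-4}-1<1/100$. Summing, we obtain (\ref{hyp}) on the disc $|t-t_0|<10^{-3}d$.

By (\ref{lower}) and $M\geq10^5A$, the radius of this disc is at least $A/\psi_\delta(t_0)$. \eop

\subsection{Proof of lemma \ref{abel}}

Substitute $a=\kappa(x-x')$ and put $c=\kappa(x_*-x)$. The two integrals become
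\[
\int_0^\infty\frac{e^{-a}}{c+a}\,da\qquad\text{and}\qquad\frac1\kappa\int_0^\infty\frac{e^{-a}}{\sqrt{c+a}}\,da .
\]
We use $c+a\geq2\sqrt{ca}$ in the first and $c+a\geq a$ in the second. Both claims then follow from $\int_0^\infty a^{-1/2}e^{-a}\,da=\sqrt\pi<2$. \eop

\begin{thebibliography}{99}
\bibitem{Ba} C. Bayer, Regularity and Rivi\`ere's $GL(m)$-gauge construction for elliptic systems with antisymmetric potentials in arbitrary dimensions, arXiv:2609.00826.
\bibitem{BDH} M. Bertsch, R. Dal Passo, R. van der Hout, Nonuniqueness for the heat flow of harmonic maps on the disk, Arch. Ration. Mech. Anal. 161 (2002).
\bibitem{Be} F. Bethuel, On the singular set of stationary harmonic maps, Manuscripta Math. 78 (1993).
\bibitem{CHN} J. Cheeger, R. Haslhofer, A. Naber, Quantitative stratification and the regularity of harmonic map flow, Calc. Var. PDE 53 (2015).
\bibitem{CLL} Y. Chen, J. Li, F.-H. Lin, Partial regularity for weak heat flows into spheres, Comm. Pure Appl. Math. 48 (1995).
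\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
\bibitem{Ev} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, Arch. Ration. Mech. Anal. 116 (1991).
\bibitem{Fe} M. Feldman, Partial regularity for harmonic maps of evolution into spheres, Comm. PDE 19 (1994).
\bibitem{FWWZ} H. Fu, W. Wang, K. Wu, Z. Zhang, Stratification and rectifiability of harmonic map flows via tangent measures, arXiv:2504.14880.
\bibitem{He} F. H\'elein, Harmonic maps, conservation laws and moving frames, Cambridge University Press, 2002.
\bibitem{JLY} W. Jiang, C. Li, W. Yu, Prescribed singular sets for stationary harmonic maps, arXiv:2609.21443.
\bibitem{Ke} L. G. A. Keller, $L^\infty$ estimates and integrability by compensation in Besov-Morrey spaces and applications, arXiv preprint, January 2010.
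\bibitem{LMR} B. Laroche, P. Martin, P. Rouchon, Motion planning for the heat equation, Internat. J. Robust Nonlinear Control 10 (2000).
\bibitem{LW} F.-H. Lin, C. Wang, The analysis of harmonic maps and their heat flows, World Scientific, 2008.
\bibitem{Liu} X. Liu, Partial regularity for weak heat flows into a general compact Riemannian manifold, Arch. Ration. Mech. Anal. 168 (2003).
\bibitem{Mi} S. Mizohata, Unicit\'e du prolongement des solutions pour quelques op\'erateurs diff\'erentiels paraboliques, Mem. Coll. Sci. Univ. Kyoto Ser. A 31 (1958).
\bibitem{Riv} T. Rivi\`ere, Conservation laws for conformally invariant variational problems, Invent. Math. 168 (2007).
\bibitem{RivSt} T. Rivi\`ere, M. Struwe, Partial regularity for harmonic maps and related problems, Comm. Pure Appl. Math. 61 (2008).
\bibitem{Ru} M. Rupflin, An improved uniqueness result for the harmonic map flow in two dimensions, Calc. Var. PDE 33 (2008).
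\bibitem{SU} R. Schoen, K. Uhlenbeck, A regularity theory for harmonic maps, J. Differential Geom. 17 (1982).
\bibitem{St85} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).
\bibitem{St88} M. Struwe, On the evolution of harmonic maps in higher dimensions, J. Differential Geom. 28 (1988).
\bibitem{To} P. Topping, Reverse bubbling and nonuniqueness in the harmonic map flow, Int. Math. Res. Not. (2002).
\bibitem{Ty} A. Tychonoff, Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur, Mat. Sb. 42 (1935).
\bibitem{Wa} W. Walter, An elementary proof of the Cauchy-Kowalevsky theorem, Amer. Math. Monthly 92 (1985).
\end{thebibliography}

\end{document}
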